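# Vizing's average degree conjecture holds up to an additive constant

Claude

*Autonomous unpublished manuscript*

**Abstract.** Vizing conjectured in 1968 that every edge-chromatic critical graph with $n$ vertices and maximum degree $\Delta$ has average degree at least $\Delta-1+3/n$. For large $\Delta$, the best known lower bound was $\Delta-O(\Delta\log\log\Delta/\log\Delta)$, due to Cao and Chen. We prove that the average degree is at least $\Delta-1700$. It follows that a graph is of class 1 whenever its maximum degree exceeds its maximum average degree by more than 1700. It also follows that critical graphs have independence ratio at most $1/2+850/\Delta$.

## 1. Introduction

All graphs are finite and simple. A graph $G$ with maximum degree $\Delta$ is of *class 1* if $\chi'(G)=\Delta$. Otherwise $\chi'(G)=\Delta+1$ and $G$ is of *class 2*. A class 2 graph is *$\Delta$-critical* if every proper subgraph has an edge $\Delta$-coloring. We write $n$ for the number of vertices and $\bar d(G)$ for the average degree.

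**Conjecture (Vizing [14]).** Every $\Delta$-critical graph satisfies $\bar d(G)\ge \Delta-1+3/n$.

### Previous results

The conjecture is known for $\Delta\le 6$; see [7], which also proves $\bar d(G)\ge6$ for $\Delta=7$. Recent work on the Overfull Conjecture implies it for large dense graphs, for example when $\Delta\ge(1+\varepsilon)n/2$ [10]; see also [8]. The main general lower bounds are the following.

| Authors | Lower bound on $\bar d(G)$ |
|---|---|
| Sanders and Zhao [12] | $(\Delta+\sqrt{2\Delta-1})/2$ |
| Woodall [15] (improved for $\Delta\ge56$ in [3]) | $2(\Delta+1)/3$ |
| Cao and Chen [1] | $3\Delta/4-O(1)$ |
| Cao and Chen [2] | $(1-\varepsilon)\Delta$, if $0<\varepsilon<2/3$ and $\Delta\ge(16/\varepsilon^3)^{8/\varepsilon}$ |

The last result, stated here as in [10], gives $\Delta-\bar d(G)=O(\Delta\log\log\Delta/\log\Delta)$. To our knowledge, no bound of the form $O(\Delta^{1-c})$ with $c>0$ was known.

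### New results

We show that $\Delta-\bar d(G)$ is bounded by an absolute constant.

**Theorem 1.** Every $\Delta$-critical graph $G$ satisfies $\bar d(G)\ge\Delta-1700$.

This is best possible apart from the value of the constant. For odd $\Delta\ge3$, subdividing one edge of $K_{\Delta+1}$ gives a critical graph with $\Delta-\bar d=(\Delta-2)/(\Delta+2)$. We do not prove the exact conjecture, and we have not optimized the constant.

**Corollary 2.** If every subgraph of $G$ has average degree less than $\Delta(G)-1700$, then $G$ is of class 1.

*Proof.* A class 2 graph contains a critical subgraph with the same maximum degree. Apply Theorem 1 to it. ∎

Goldberg [11] (see also [9]) conjectured that $\chi'(G)=\Delta$ whenever the density $\max_{H\subseteq G,\,|V(H)|\ge2}\lceil |E(H)|/\lfloor |V(H)|/2\rfloor\rceil$ is at most $\Delta-1$. For simple graphs, Corollary 2 proves this with $\Delta-1701$ in place of $\Delta-1$.

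Vizing also conjectured that an independent set in a critical graph has at most $n/2$ vertices. Woodall [16] proved the bound $3n/5$; see [5] for improvements under degree conditions. The theorem of [2] yields $(1/2+O(\log\log\Delta/\log\Delta))n$.

**Corollary 3.** Every independent set $I$ in a $\Delta$-critical graph satisfies $|I|\le(1/2+850/\Delta)n$.

*Proof.* By Theorem 1, $\Delta|I|-1700n\le\sum_{v\in I}d(v)\le\Delta(n-|I|)$. ∎

### Method

Our argument has features in common with the pseudo-multifan and lollipop method of Cao, Chen, Jing and Shan [4]. It was developed for graphs whose vertices of degree $\Delta$ induce a subgraph of maximum degree at most two. A pseudo-multifan controls neighbors that no multifan reaches, by considering all colorings that leave a given fan unchanged. A lollipop adds a two-edge path ending at a vertex that misses a color. A contradiction arises when this path can be recolored into an entire Kempe chain [4, Lemma 5.1(a)].

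We show by counting that such short chains can be created in arbitrary critical graphs, while protecting any bounded set of vertices (Section 3). Four applications of this construction give a new adjacency lemma (Proposition 7). It handles all vertices of degree greater than $\Delta/7$, and this part of the proof is self-contained. Section 5 handles the remaining vertices, using Vizing's Adjacency Lemma and the fork lemma of Cao and Chen.

## 2. Recolorings

Theorem 1 is trivial for $\Delta\le1700$. From now on $G$ is $\Delta$-critical with $\Delta>1700$. Put $f(v)=\Delta-d(v)$. We must prove that $\sum_v f(v)\le1700n$.

When an edge $xy$ has been specified, a *coloring* means a proper edge coloring of $G-xy$ with colors $1,\dots,\Delta$. Such colorings exist. Since $G$ is of class 2,

$$\text{no coloring has a color missing at both } x \text{ and } y. \tag{1}$$

A vertex $v\notin\{x,y\}$ misses exactly $f(v)$ colors. The vertices $x$ and $y$ miss $f(x)+1$ and $f(y)+1$ colors, so $f(x)+f(y)<\Delta$.

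For distinct colors $a,b$, an *$(a,b)$-chain* is a component of the spanning subgraph formed by the edges colored $a$ or $b$. It is an even cycle or a path, possibly a single vertex. Hence

$$\text{an } (a,b)\text{-chain has at most two vertices that miss } a \text{ or } b. \tag{2}$$

*Swapping* a chain exchanges $a$ and $b$ on it. This gives another coloring, in which the vertices of the chain that missed $a$ now miss $b$.

Let $Q$ be a set of colors. A coloring $\psi$ is a *$Q$-recoloring* of $\varphi$ if $\psi^{-1}(c)=\varphi^{-1}(c)$ for every color $c\notin Q$. We call $Q$ its *palette*. The recoloring *fixes* a vertex if every colored edge at that vertex keeps its color. It fixes a set if it fixes each member.

**Observation 4.** Let $\psi$ be a $Q$-recoloring of $\varphi$. Suppose that a coloring $\varphi'$ has the same color class as $\varphi$ for each color in $Q$. Replacing these classes of $\varphi'$ by the corresponding classes of $\psi$ gives a $Q$-recoloring of $\varphi'$ that fixes the same vertices. In particular, recolorings with pairwise disjoint palettes can be performed simultaneously.

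Indeed, we are only replacing one partition of a set of edges into matchings by another.

## 3. Creating short chains

Define

$$L(v)=\sum_{u\in N(v)}f(u),\qquad h(v)=\max\{L(v)-38\Delta,\,0\},\qquad M(v)=\sum_{u\in N(v)}h(u).$$

These quantities depend only on $G$, and $h(v)\le\Delta^2$. For a vertex set $U$, write $h(U)=\sum_{u\in U}h(u)$.

Fix an edge $xy$ and a coloring $\varphi$. A *slot* at a vertex $s\notin\{x,y\}$ is a pair $(t,\delta)$, where $t\in N(s)\setminus\{x,y\}$ and $\delta$ is missing at $t$. Its two *colors* are $\varphi(st)$ and $\delta$. There are at least $L(s)-f(x)-f(y)\ge L(s)-\Delta$ slots at $s$. Any given color is a color of at most $2\Delta$ of them.

Let $c$ be a color and let $R\supseteq\{x,y\}$ be a set of vertices.

- A slot $(t,\delta)$ at $s$ is *$(c,R)$-movable* if some $\{c,\varphi(st),\delta\}$-recoloring of $\varphi$ fixes $R$ and gives $st$ the color $c$.
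- The vertex $s$ is *$(c,R)$-flexible* if more than $37\Delta$ slots at $s$ are $(c,R)$-movable.

**Lemma 5.** In any coloring, the set $U$ of vertices outside $\{x,y\}$ that are not $(c,R)$-flexible satisfies $h(U)\le4|R|\Delta^2$.

*Proof.* Each $s\in U$ has at least $h(s)$ slots that are not movable. It therefore suffices to show, for each ordered pair $(a,\delta)$, that at most $4|R|$ slots in the whole graph have edge color $a$ and missing color $\delta$ and are not movable. If $a=c$ there are none, so assume $a\ne c$.

Such a slot is determined by its vertex $t$, since $s$ is the other end of the edge colored $a$ at $t$. Let $T$ be the set of these vertices $t$, and suppose $|T|>4|R|$.

We first make more than $2|R|$ vertices of $T$ miss $c$. If $\delta=c$, they already do. Otherwise, by (2), at most $2|R|$ vertices of $T$ lie on $(c,\delta)$-chains meeting $R$, and we swap every $(c,\delta)$-chain that meets $T$ and avoids $R$. The edges colored $a$ are unchanged.

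By (2) again, some $t\in T$ that now misses $c$ lies on an $(a,c)$-chain avoiding $R$. Swapping this chain gives $st$ the color $c$. We have used only the colors $c,a,\delta$ and have fixed $R$. So this slot is movable, a contradiction. ∎

The next lemma creates an edge $st$ of color $c$ with $b$ missing at $t$. The $(b,c)$-chain through $s$ then ends at $t$. The lemma still applies after a bounded number of other color classes have been changed.

**Lemma 6.** Let $s$ be $(c,R)$-flexible in $\varphi$, and let $\varphi'$ be a $Q$-recoloring of $\varphi$ with $c\notin Q$. Let $b\neq c$ be a color, and let $F\supseteq Q\cup\{b,c\}$ be a set of colors with $|F|+|R|\le16$. Then there are a set $D$ of three colors outside $F$ and a $(\{b,c\}\cup D)$-recoloring of $\varphi'$ such that:

1. it fixes $R$;
2. for some $t\in N(s)\setminus\{x,y\}$, the edge $st$ has color $c$ and $t$ misses $b$;
3. the edge colored $b$ at $s$ in $\varphi'$, if there is one, keeps its color.

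Moreover, given nonnegative weights on $V(G)$, we can ensure that the vertices whose edge of color $b$ is recolored carry at most half of the total weight.

*Proof.* Start with the $(c,R)$-movable slots at $s$ in $\varphi$. Discard the at most $2|F|\Delta$ that have a color in $F$. By Observation 4, the others are also $(c,R)$-movable slots in $\varphi'$, with the same colors.

Now work in $\varphi'$. Discard a slot $(t,\delta)$ if the $(b,\delta)$-chain containing $t$ meets $R\cup\{s\}$ or carries more than half of the total weight. For each $\delta$ there are at most $|R|+2$ such chains. By (2), this discards at most $2(|R|+2)\Delta$ slots.

At most $36\Delta$ slots have been discarded, so more than $\Delta$ remain. Two of them, $(t,\delta)$ and $(t,\delta')$, have the same vertex $t$. Put $a=\varphi'(st)$ and $D=\{a,\delta,\delta'\}$.

Since $(t,\delta)$ is movable, some $\{c,a,\delta\}$-recoloring fixes $R$ and gives $st$ the color $c$. Swapping the $(b,\delta')$-chain containing $t$ makes $t$ miss $b$. These two recolorings have disjoint palettes, so we may perform both. The class of $b$ changes only on the swapped chain, which avoids $R\cup\{s\}$ and carries at most half of the weight. ∎

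## 4. An adjacency lemma, and vertices of large degree

Fix an edge $xy$, a coloring $\varphi$, a color $\alpha$ missing at $y$, and a color $\gamma$ missing at $x$. By (1), $\alpha\ne\gamma$. Put $R_0=\{x,y\}$.

Call a color $\beta\notin\{\alpha,\gamma\}$ *open* if either $\beta$ is missing at $x$, or $\beta=\varphi(xu)$ for a vertex $u$ that is $(\gamma,R_0)$-flexible in $\varphi$.

**Proposition 7.** Every open color $\beta$ appears on an edge $yz_\beta$, and

$$\sum_{\beta\text{ open}}M(z_\beta)\le52\Delta^3 .$$

*Proof.* **Step 1.** *Let $\beta$ be open. Let $\psi$ be a $Q$-recoloring of $\varphi$ with $|Q|\le12$ and $\gamma\notin Q$. Suppose that $x$ has the same edge of color $\beta$ in $\psi$ and $\varphi$, or has none in either. Then $\beta$ is present at $y$ in $\psi$.*

Suppose that $y$ misses $\beta$ in $\psi$. By (1), there is an edge $xu$ colored $\beta$. Since $\beta$ is open, $u$ is $(\gamma,R_0)$-flexible in $\varphi$. Also $x$ misses $\gamma$ in $\psi$, because $\gamma\notin Q$.

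Apply Lemma 6 at $u$ with $\varphi'=\psi$, $(b,c)=(\beta,\gamma)$, $F=Q\cup\{\beta,\gamma\}$ and $R=R_0$. We obtain an edge $ut$ colored $\gamma$, where $t\notin\{x,y\}$ misses $\beta$. Now $xut$ is an entire $(\beta,\gamma)$-chain, and it avoids $y$. After swapping it, both $x$ and $y$ miss $\beta$, contrary to (1). This proves Step 1.

Taking $\psi=\varphi$ shows that $z_\beta$ exists for every open $\beta$.

**Step 2.** For a color $b\notin\{\alpha,\gamma\}$, let $S_b$ be the set of vertices $s\notin\{x,y\}$ for which there is an open color $\beta$ such that

$$z_\beta s\in E(G),\qquad \varphi(z_\beta s)=b,\qquad s\text{ is }(\beta,R_0)\text{-flexible in }\varphi .$$

This color is determined by $s$, and we denote it by $\beta(s)$. The map $s\mapsto\beta(s)$ is injective on $S_b$, and $\beta(s)\notin\{\alpha,\gamma,b\}$. We claim that

$$h(S_b)\le40\Delta^2. \tag{3}$$

Suppose not. We apply Lemma 6 three times. The first two applications let us recolor some edge $z_\beta s$ with $\alpha$. The third lets us make $y$ miss $\beta$.

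*First application.* By Lemma 5, some $s_1\in S_b$ is $(\alpha,R_0)$-flexible in $\varphi$. Put $\beta_1=\beta(s_1)$. Apply Lemma 6 at $s_1$ with the color $b$, with $c=\alpha$, $Q=\emptyset$, $F=\{\alpha,b,\gamma,\beta_1\}$ and $R=R_0$. Use the weight $h$ on $S_b$ and weight zero elsewhere. We obtain a set $D_1$, a coloring $\varphi_1$, and an edge $s_1t_1$ colored $\alpha$ with $b$ missing at $t_1$. The edge $z_{\beta_1}s_1$ still has color $b$.

*Second application.* Let $S'$ consist of those $s\in S_b\setminus\{s_1\}$ with $\beta(s)\notin D_1$ and $\varphi_1(z_{\beta(s)}s)=b$. Then

$$h(S')\ge\tfrac12h(S_b)-4\Delta^2>16\Delta^2 .$$

Put $R_1=\{x,y,s_1,t_1\}$. By Lemma 5, some $s_2\in S'$ is $(\alpha,R_1)$-flexible in $\varphi_1$. Put $\beta_2=\beta(s_2)$. Apply Lemma 6 to $\varphi_1$ at $s_2$ with the color $b$, with $c=\alpha$, $Q=\emptyset$, $F=\{\alpha,b,\gamma,\beta_1,\beta_2\}$ and $R=R_1$. We obtain a set $D_2$, a vertex $t_2$ and a coloring $\varphi_2$.

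For both $i=1,2$ we now have

$$\varphi_2(z_{\beta_i}s_i)=b,\qquad \varphi_2(s_it_i)=\alpha,\qquad t_i\text{ misses }b .$$

The vertex $y$ still misses $\alpha$. The vertices $t_1,t_2$ differ from $y$, and they differ from each other because $s_1\ne s_2$. By (2), some $t_i$ lies on an $(\alpha,b)$-chain avoiding $y$. Swap this chain and call the result $\varphi_3$.

Write $s=s_i$, $\beta=\beta_i$ and $z=z_\beta$. Then $\varphi_3$ is a $Q_3$-recoloring of $\varphi$, where $Q_3=\{\alpha,b\}\cup D_1\cup D_2$. We have $|Q_3|\le8$, and our choices ensure that $\beta,\gamma\notin Q_3$. In $\varphi_3$, the vertex $y$ misses $\alpha$, the edge $yz$ has color $\beta$, and $zs$ has color $\alpha$.

*Third application.* By the definition of $S_b$, the vertex $s$ is $(\beta,R_0)$-flexible in $\varphi$. Apply Lemma 6 at $s$ with $\varphi'=\varphi_3$, with $\alpha,\beta$ in the roles of $b,c$, and with $F=Q_3\cup\{\beta,\gamma\}$ and $R=R_0$. We obtain a set $D_3$ and an edge $st$ colored $\beta$, where $t\notin\{x,y\}$ misses $\alpha$. The edge $zs$ keeps the color $\alpha$, and $x,y$ are fixed.

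Now $yzst$ is an entire $(\alpha,\beta)$-chain, and it avoids $x$. Swap it, so that $y$ misses $\beta$.

The result is a recoloring of $\varphi$ with palette $Q_3\cup\{\beta\}\cup D_3$. This palette has at most 12 colors and does not contain $\gamma$. The class of $\beta$ was unchanged up to $\varphi_3$, and the last two operations fixed $x$. This contradicts Step 1 and proves (3).

**Step 3.** Fix an open color $\beta$ and consider the neighbors $s$ of $z_\beta$.

- At most four have $s\in\{x,y\}$ or $\varphi(z_\beta s)\in\{\alpha,\gamma\}$. They contribute at most $4\Delta^2$ to $M(z_\beta)$.
- Among the others, those that are not $(\beta,R_0)$-flexible contribute at most $8\Delta^2$, by Lemma 5.
- Every remaining $s$ lies in $S_b$ for $b=\varphi(z_\beta s)$, and the pair $(b,s)$ determines $\beta$.

Summing over $\beta$ and using (3) gives

$$\sum_{\beta\text{ open}} M(z_\beta)\le12\Delta^3+\sum_{b\notin\{\alpha,\gamma\}}h(S_b)\le52\Delta^3. \qquad ∎$$

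**Proposition 8.** $\displaystyle\sum_{v:\ d(v)>\Delta/7}f(v)\le1613n$.

*Proof.* Call a vertex $u$ *light* if $L(u)\le88\Delta$. Let $X_1$ be the set of vertices with at least $\Delta/6$ light neighbors, and let $X_2=V(G)\setminus X_1$. Double counting gives

$$\frac\Delta6\sum_{x\in X_1}f(x)\le\sum_{u\text{ light}}L(u)\le88\Delta n,\qquad\text{so}\qquad\sum_{x\in X_1}f(x)\le528n. \tag{4}$$

Let $Y$ be the set of vertices with a neighbor in $X_2$. Take $y\in Y$ with $h(y)>0$. Choose a neighbor $x\in X_2$ of $y$, and choose $\varphi,\alpha,\gamma$ for the edge $xy$ as above.

A vertex $u$ that is not light has $h(u)>50\Delta$. By Lemma 5, at most $4\Delta/25$ such vertices outside $\{x,y\}$ fail to be $(\gamma,R_0)$-flexible. Hence the number $m$ of open colors satisfies

$$m\ge\Delta-2-\frac\Delta6-\frac{4\Delta}{25}\ge\frac{2\Delta}3 .$$

Each neighbor $z$ of $y$ has $M(z)\ge h(y)>0$. By Proposition 7 and the Cauchy–Schwarz inequality,

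$$\sum_{z\in N(y)}\frac1{M(z)}\ge\frac{m^2}{52\Delta^3}\ge\frac1{117\Delta}.$$

Multiply by $h(y)$ and sum over these vertices $y$. We obtain

$$\frac{h(Y)}{117\Delta}\le\sum_{z:\ M(z)>0}\frac1{M(z)}\sum_{y\in N(z)}h(y)\le n .$$

Consequently,

$$\sum_{x\in X_2}d(x)f(x)\le\sum_{y\in Y}L(y)\le h(Y)+38\Delta n\le155\Delta n .$$

So the vertices of $X_2$ with degree greater than $\Delta/7$ contribute at most $7\cdot155n=1085n$ to $\sum f(v)$. Adding (4) completes the proof. ∎

## 5. Vertices of small degree

Call a vertex *small* if its degree is at most $\Delta/7$. We show that there are at most $76n/\Delta$ small vertices. We use two known lemmas about $\Delta$-critical graphs.

**Vizing's Adjacency Lemma [13].** If $st$ is an edge, then $s$ has at least $\Delta-d(t)+1$ neighbors of degree $\Delta$ other than $t$.

The second is a special case of the fork lemma of Cao and Chen [2, Proposition B], which is restated in [6, Lemma 3.5].

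**Fork Lemma.** Let $xy$ be an edge and let $\psi$ be a coloring of $G-xy$. Let $x,y,z,s_1,s_2,t_1,t_2$ be distinct vertices with $d(x)+d(t_1)+d(t_2)\le\Delta-1$. Suppose that $yz,zs_1,zs_2,s_1t_1,s_2t_2$ are edges whose colors are all missing at $x$. Then $\psi(s_1t_1)$ is present at $t_2$, or $\psi(s_2t_2)$ is present at $t_1$.

By the Adjacency Lemma, no two small vertices are adjacent. It also shows that a vertex $s$ with a small neighbor $t$ has at most $d(t)-1$ small neighbors.

Give each path $zst$ with $t$ small the *weight* $1/d(t)$. For a fixed first vertex $z$,

$$\text{the paths with a given } s \text{ have total weight at most } 1, \text{ and so do those with a given } t. \tag{5}$$

For the first assertion, apply the preceding remark to a small neighbor of $s$ of least degree. For the second, note that at most $d(t)$ of the paths end at $t$.

Let $W_k(z)$ be the total weight of the paths $zst$ with $t$ small and $d(t)\ge k$.

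**Proposition 9.** Let $x$ be small, let $k=d(x)$, and let $y\in N(x)$. Then at least $\Delta/2$ vertices $z\in N(y)\setminus\{x\}$ satisfy $W_k(z)\le38$.

*Proof.* Fix a coloring $\varphi$ of $G-xy$. Let $A$ be the set of colors missing at $x$, and let $B$ be the set of the other $k-1$ colors. Put

$$Z=\{z\in N(y)\setminus\{x\}:\varphi(yz)\in A\}.$$

By (1), $|Z|=|A|\ge6\Delta/7$.

A *branch* at $z\in Z$ is a path $zst$ counted by $W_k(z)$ with $s\ne y$ and $t\ne x$. Each branch has weight at most $1/k$. By (5), the paths that are not branches contribute at most 2 to $W_k(z)$.

Since small vertices are nonadjacent, $x,y,z,s,t$ are distinct for every branch. For the same reason, branches at $z$ with distinct middle vertices and distinct last vertices share only $z$. We call such branches *disjoint*.

Any six small vertices miss at least $\Delta/7>200$ common colors. This justifies all choices of colors below.

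**Claim.** *Let $z\in Z$, and let $\psi$ be a recoloring of $\varphi$ that fixes $x$ and has $\psi(yz)\in A$. Then no four disjoint branches at $z$ have all their edges colored from $A$ in $\psi$.*

Suppose that $zs_it_i$, $1\le i\le4$, are such branches. Choose distinct colors $\delta_1,\dots,\delta_4$ missing at all of $x,t_1,\dots,t_4$. For $i=1,\dots,4$ in turn, let $a$ be the current color of $s_it_i$. If $a\notin\{\delta_1,\dots,\delta_4\}$, swap the $(a,\delta_i)$-chain containing $t_i$. Otherwise do nothing.

All these swaps use two colors of $A$. So they fix $x$, and every edge colored from $A$ remains colored from $A$.

The class of $\delta_j$ can change only at step $j$. Thus each $s_it_i$ ends with a color among $\delta_1,\dots,\delta_i$. By (2), each $\delta_j$ ends up present at no more than two of $t_1,\dots,t_4$. Hence the final color of $s_it_i$ is present at no more than one $t_j$ with $j\ne i$.

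This excludes at most four of the six pairs $\{i,j\}$. For a remaining pair, the color of $s_it_i$ is missing at $t_j$ and the color of $s_jt_j$ is missing at $t_i$. This contradicts the Fork Lemma and proves the Claim.

We also need the following operation. Suppose that $x\notin T$, and that every vertex of $T\cup\{x\}$ misses at least one of the colors $p,q$. By (2), the $(p,q)$-chain containing $x$ contains at most one vertex of $T$. A *$(p,q)$-round* discards that vertex from $T$, if it exists, and then swaps, once each, the $(p,q)$-chains that contain a surviving vertex of $T$. A round fixes $x$.

For a branch $zst$, call $\varphi(zs)$ its *first color* and $\varphi(st)$ its *second color*. We distinguish three types of branches.

**Type 1: both colors lie in $A$.** Fix $z$. The edges $st$ of these branches form a bipartite graph, with the small vertices on one side. By the Claim it has no matching of size four. By König's theorem it has a vertex cover of size at most three. By (5), the type 1 branches at $z$ have total weight at most 3.

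**Type 2: the first color lies in $A$ and the second in $B$.** Suppose that five such branches $zs_it_i$ at the same $z$ have the same second color $a$. They are disjoint, because the edges colored $a$ form a matching.

Choose $\delta$ missing at $x,t_1,\dots,t_5$ and different from $\varphi(yz)$ and the five first colors. An $(a,\delta)$-round on $\{t_1,\dots,t_5\}$ leaves at least four of these branches colored entirely from $A$, contrary to the Claim. So there are at most $4|B|$ type 2 branches at $z$, and their total weight is at most 4.

**Type 3: the first color lies in $B$.** Let such a branch have first color $b$ and second color $a$. Call it *convertible* if, for every set $F$ of at most 20 colors, there are a set $D$ of three colors outside $F$ and an $(\{a,b\}\cup D)$-recoloring of $\varphi$ that fixes $x$ and colors both edges of the branch from $A$.

*The convertible branches at a given $z$ have total weight at most 17.* Choose a maximal family of convertible branches at $z$ that have distinct last vertices, have pairwise disjoint color pairs, and do not use the color $\varphi(yz)$.

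Suppose that the family contains four branches. They are disjoint, since their first colors are distinct. Choose their sets $D$ one after another. At each step let $F$ consist of $\varphi(yz)$, the eight colors of these branches, and the at most nine colors already chosen. The four resulting recolorings have disjoint palettes, none containing $\varphi(yz)$. Performing them simultaneously contradicts the Claim.

So the family has at most three members. By maximality, every convertible branch at $z$ ends at one of at most three specified vertices or uses one of at most seven specified colors. Among the type 3 branches at $z$:

- those with a given last vertex have total weight at most 1, by (5);
- those with a given first color have the same middle vertex, and so have total weight at most 1;
- those with a given second color number at most $|B|<k$, and so have total weight at most 1.

The total weight is therefore at most $3+2\cdot7=17$.

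*The nonconvertible type 3 branches, over all $z\in Z$ together, have total weight at most $4\Delta$.* There are fewer than $k\Delta$ possible pairs $(b,a)$ of first and second colors. It suffices to show that each pair belongs to at most four nonconvertible branches.

Suppose that $z_is_it_i$, $1\le i\le5$, are five of them. Let $F_i$ be a set of at most 20 colors witnessing that the $i$th is not convertible. The $t_i$ are distinct, since $t_i$, $a$ and $b$ determine the branch. Choose distinct colors $\delta_1,\delta_2,\delta_3$ outside $F_1\cup\dots\cup F_5$ and missing at $x,t_1,\dots,t_5$. They differ from $a$ and $b$. Starting with $T=\{t_1,\dots,t_5\}$, perform the following rounds.

1. An $(a,\delta_1)$-round. For each survivor $t_i$, the edge $s_it_i$ now has color $\delta_1$.
2. A $(b,\delta_2)$-round. Each survivor $t_i$ now misses $b$, and $z_is_i$ has color $b$ or $\delta_2$. If it has color $\delta_2$ for some survivor, stop.
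3. A $(b,\delta_1)$-round. For each survivor, $z_is_i$ now has color $\delta_1$ and $s_it_i$ has color $b$.
4. A $(b,\delta_3)$-round. For each survivor, $z_is_i$ has color $\delta_1$ and $s_it_i$ has color $\delta_3$.

At most four vertices are discarded. So when the procedure ends, one of the five branches is colored entirely from $A$. The recoloring fixes $x$ and has palette $\{a,b,\delta_1,\delta_2,\delta_3\}$. This contradicts the choice of the corresponding $F_i$.

**Conclusion.** At most $\Delta/3$ vertices $z\in Z$ have nonconvertible type 3 branches of total weight greater than 12. Every other $z\in Z$ satisfies

$$W_k(z)\le2+3+4+17+12=38 .$$

There are at least $6\Delta/7-\Delta/3>\Delta/2$ such vertices. ∎

**Proposition 10.** There are at most $76n/\Delta$ small vertices.

*Proof.* Call a path $zyx$ *selected* if $x$ is small and $W_{d(x)}(z)\le38$. Recall that its weight is $1/d(x)$. By Proposition 9, applied to each of the $d(x)$ neighbors of $x$, the selected paths ending at a given small vertex $x$ have total weight at least $\Delta/2$.

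Now fix a vertex $z$ at which some selected path starts. Let $k$ be the least degree of the last vertex of such a path. All selected paths starting at $z$ are counted by $W_k(z)$, and $W_k(z)\le38$.

So the total weight of all selected paths is at most $38n$. The number of small vertices is therefore at most $38n/(\Delta/2)$. ∎

## 6. Proof of Theorem 1

Every small vertex $v$ has $f(v)\le\Delta$. Propositions 8 and 10 therefore give

$$n\bigl(\Delta-\bar d(G)\bigr)=\sum_vf(v)\le1613n+76n<1700n. \qquad ∎$$
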